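\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\X{\mathcal X}
\def\T{\mathcal T}
\def\D{\mathcal D}
\def\Vb{\overline{\mathcal V}}
\def\Db{\overline{\mathbb D}}
\def\db{\overline\partial}
\def\bT{{}^b\!T}
\def\rr{\mathfrak r}
\def\HH{\mathfrak H}
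\def\inner{\mathbf i}
\def\e{\varepsilon}

\begin{document}

\title{The Riemann--Roch theorem for complex $b$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We form the Hilbert series of the indicial cohomology of a compact complex $b$-manifold and prove that it extends meromorphically to the plane, with poles only at the origin and at the complex periods of the canonical flow on the boundary. The Euler characteristic of the weighted $b$-Dolbeault complex is the Todd integral plus the constant term of this series. No invariant metric and no condition on the Levi form is needed. We also obtain zeta functions whose divisor is given by the indicial cohomology and whose functional equation is given by the Todd integral.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a compact complex $b$-manifold of dimension $2n+2$. This means that $\M$ is a compact manifold with boundary whose $b$-tangent bundle (Melrose \cite{Mel}) carries an integrable complex structure. Real blowups of compact complex manifolds at points or along smooth hypersurfaces are the basic examples. Let $\rr$ be a defining function for $\partial\M$ and $E\to\M$ a holomorphic vector bundle. For real $s$ outside a discrete set, the $\db$-complex on the weighted spaces $\rr^sH_b^\infty(\M;{}^b\!\Lambda^{0,q}\otimes E)$ has finite-dimensional cohomology. We compute its Euler characteristic $\chi_s(\M,E)$ in holomorphic terms.

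Mendoza \cite{Me} attached to the boundary a nowhere vanishing real vector field $\T$ and the indicial cohomology sheaves $\HH^q$ on $\C$. The stalk $\HH^q_\sigma$ accounts for classes that behave like $\rr^{i\sigma}$ times powers of $\log\rr$. He described these stalks when $\T$ preserves a Hermitian metric. In that case $\partial\M$ resembles the circle bundle of a holomorphic line bundle, and the stalks take the place of the cohomology of the powers of that bundle. In general there is no such metric; the flow of $\T$ can even be Anosov. Set
\begin{equation}\label{Hilbert}
\mu(\sigma)=\sum_q(-1)^q\dim\HH^q_\sigma,\qquad
H_s(t)=\sum_{\Im\sigma<-s}\mu(\sigma)e^{-\sigma t}.
\end{equation}
We call $H_s$ the Hilbert series of the boundary. It converges in a sector about the positive imaginary axis. For every $\M$ and $E$ we prove the following.
\begin{enumerate}
\item The function $H_s$ extends meromorphically to $\C$. Its nonzero poles are complex periods of closed orbits of $\T$, and at nondegenerate orbits the residues are given by a Lefschetz formula (Theorem~\ref{Meromorphic}).
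\item With $\CT$ denoting the constant term of the Laurent series at $t=0$,
\begin{equation}\label{RR}
\chi_s(\M,E)=\int_\M\Td(\bT^{1,0}\M)\ch(E)+\CT H_s .
\end{equation}
The coefficients of the principal part of $H_s$ at $0$ are characteristic numbers of the boundary (Theorem~\ref{RiemannRoch}).
\item The function $\mu$ is the divisor of two zeta functions, attached to the forward and the backward flow. Their quotient is the exponential of a Todd integral (Theorem~\ref{Zeta}).
\end{enumerate}
Neither term on the right of \eqref{RR} involves a metric. A consequence of (3) is that the Ruelle zeta function of a transversal CR flow with nondegenerate closed orbits is meromorphic and satisfies a functional equation, whether or not the flow is hyperbolic (Corollary~\ref{Ruelle}).

For $n=0$, \eqref{RR} is the classical Riemann--Roch theorem, which is treated by $b$-methods in \cite[Chapter 6]{Mel}. In higher dimensions the theory of Atiyah, Patodi and Singer \cite{APS,Mel} expresses such an index through an eta invariant, which depends on a metric and on the whole spectrum of an operator on the boundary. In \eqref{RR} only cohomology enters. Degeratu \cite{De} related eta invariants to Hilbert series for quotients of $\C^{n+1}$ by finite groups, and Jayasinghe, Taylor and Yu \cite{JTY} study equivariant boundary terms for cones with isometric group actions. With an invariant metric, $H_s$ belongs to the theory of transversally elliptic operators \cite{At}; for Sasakian links it corresponds to the index character of Martelli, Sparks and Yau \cite{MSY}. For noncompact groups there is H\"ormander's distributional index \cite[Appendix II]{Si}. Statements like (1) and (3) are known for locally symmetric spaces, where they come from the Selberg trace formula; see Millson \cite{Mi}, Cartier and Voros \cite{CV}, and Bunke and Olbrich \cite{BO}. Ruelle zeta functions of smooth Anosov flows are meromorphic by \cite{GLP}. Work subsequent to \cite{Me} includes the analysis of cone complexes by Krainer and Mendoza \cite{KM}, the Newlander--Nirenberg theorem of Barron and Francis \cite{BF}, which we use, and its formal analogue for corners by Arg\"uz and Joyce \cite{AJ}.

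Section~\ref{sCylinder} describes the cylinder that models $\M$ at the boundary, together with its holomorphic flow. Section~\ref{sIndicial} expresses the numbers $\mu(\sigma)$ through a trace. In Section~\ref{sHilbert} we recognize $H_s(t)$ as the integral of a Green kernel over the graph of the flow at time $t$, which gives (1).

In Section~\ref{sParametrix} we construct a parametrix for $\db$ whose remainder yields the Todd form and whose restriction to that graph has no constant term. The idea of deriving Riemann--Roch from a Bochner--Martinelli parametrix is due to Toledo and Tong \cite{TT}, and invariant theory is used as in \cite{ABP}.

Section~\ref{sRR} contains the proof of (2), and Section~\ref{sZeta} that of (3). Our conventions on supertraces are collected in an appendix.

\section{The boundary and its cylinder}\label{sCylinder}

Let $\N$ be a union of components of $\partial\M$. We recall some facts from \cite[Sections 4 and 6]{Me}. The restriction of $\bT^{0,1}\M$ to $\N$ maps isomorphically onto an involutive subbundle $\Vb\subset\C T\N$, and $\mathcal V\cap\Vb$ is spanned by $\T$. The form $\db\rr/\rr$ restricts to a section $\beta$ of $\Vb{}^*$ with $\langle\beta,\T\rangle=a-i$, where $a$ is a real function. The indicial family of $\db$, that is, the restriction of $\rr^{-i\sigma}\db\rr^{i\sigma}$ to $\N$, is the family of elliptic complexes
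\begin{equation*}
\D(\sigma)=\Db+\sigma\alpha\quad\text{on }C^\infty(\N;\Lambda^\bullet\Vb{}^*\otimes E),\qquad \alpha=i\beta\wedge{}.
\end{equation*}
The set $\Sigma$ of those $\sigma$ for which $\D(\sigma)$ is not exact meets each horizontal strip in a finite set. We call $s\in\R$ \emph{regular} if $\Sigma$ misses the line $\Im\sigma=-s$. The stalk $\HH^q_{\sigma_0}$ is the $q$-th cohomology of $\D(\sigma)$ acting on germs at $\sigma_0$ of meromorphic functions of $\sigma$ modulo holomorphic ones. It vanishes if $\sigma_0\notin\Sigma$. From now on $\mu$ and $H_s$ are defined by \eqref{Hilbert} using the stalks of $\N$.

Let $\X=\N\times\R$, with variable $u\in\R$. Identify the interior of a collar of $\N$ with a set $\{u<u_0\}$ in $\X$ so that $u=\log\rr$, and identify bundles over the collar with pullbacks from $\N$. The \emph{translates} of an object on $\M$ are its pullbacks by $(p,u)\mapsto(p,u-R)$. If the object is smooth up to the boundary, its translates converge as $R\to\infty$, locally uniformly with all derivatives, to a translation invariant object on $\X$. We call this its \emph{limit}. In this way $\X$ becomes a complex manifold and $E$ a holomorphic bundle over it, with
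\begin{equation*}
T^{0,1}\X=\{V+\langle\beta,V\rangle\partial_u:V\in\Vb\},\qquad \db=\Db+\beta\wedge\partial_u .
\end{equation*}
Since $\partial_u$ preserves the complex structure, $Z=\frac12(\T+(a+i)\partial_u)$ is a holomorphic vector field. If $\mathfrak a$ denotes the flow of $\T$, then $Z$ generates the holomorphic action of $\C$ given by
\begin{equation}\label{Flow}
g_t(p,u)=\Big(\mathfrak a_{\Re t}(p),\ u-\Im t+\int_0^{\Re t}a(\mathfrak a_x(p))\,dx\Big).
\end{equation}

By \cite[Theorem 1.2]{BF}, near any boundary point of a complex $b$-manifold there are smooth coordinates $x\geq 0$, $y$, $z^1,\dots,z^n$ in which $\bT^{0,1}$ is spanned by $x\partial_x+i\partial_y$ and the $\partial_{\bar z^j}$. With $z^0=y-i\log x$, the functions $z^0,\dots,z^n$ are holomorphic coordinates in the interior, and their differentials form a smooth frame of ${}^b\!\Lambda^{1,0}$ up to the boundary. The total space of $E$ is also a complex $b$-manifold \cite[Section 3]{Me}. The vertical differentials of its coordinates along the zero section are holomorphic sections spanning $E^*$. Hence $E$ has local holomorphic frames that are smooth up to the boundary.

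We fix a finite cover of $\M$ by sets carrying holomorphic coordinates $z_\nu$ and holomorphic frames $e_\nu$ of $E$, of the kind just described at the boundary, and a subordinate partition of unity $\rho_\nu$. After subtracting $iR$ from $z^0_\nu$, the translates of a boundary chart $z_\nu$ converge to holomorphic coordinates on $\X$ in which $Z=\partial_{z^0}$. The limits of the $e_\nu$ are holomorphic frames whose transition functions do not depend on $u$, and so are annihilated by $Z$. We lift $g_t$ to $E$ by declaring these frames invariant, and write $U_t=g_t^*$ for the action on $E$-valued $(0,\bullet)$-forms. Braces will denote anticommutators and $\inner$ interior multiplication. In the above coordinates one sees that
\begin{equation}\label{Cartan}
U_t\db=\db U_t,\qquad \partial_{\bar t}U_t=\{\db,\inner_{\bar Z}\}U_t .
\end{equation}

\begin{definition}
The \emph{complex period} of a closed orbit $\gamma$ of $\T$ with least period $T$ is $\ell_\gamma=\int_0^T(1+ia(\gamma(x)))\,dx$. We let $\Lambda$ be the set consisting of $0$ and all numbers $k\ell_\gamma$, $k\in\Z$.
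\end{definition}

By \eqref{Flow}, $g_t$ has a fixed point if and only if $t\in\Lambda$. At a point over $\gamma$, let $P_\gamma$ and $h_\gamma$ be the maps induced by $g_{\ell_\gamma}$ on $T^{1,0}\X/\C Z$ and on $E$. These are the complex linearized Poincar\'e map and the holonomy of $\gamma$.

\begin{lemma}\label{Discrete}
The set $\Lambda$ is closed and discrete. For each $\ell\in\Lambda$ there are $c,M>0$ such that $\dist(g_tp,p)\geq c|t-\ell|^M$ for all $p\in\X$ and all $t$ near $\ell$. Here the distance is that of a translation invariant metric.
\end{lemma}

\begin{proof}
The quotient $\mathcal Y$ of $\X$ by $u\mapsto u+1$ is a compact complex manifold, and $\mathcal F=\{(p,t):g_tp=p\}$ is an analytic subset of $\mathcal Y\times\C$. By Remmert's theorem its projection to $\C$ is analytic. The projection contains $\Lambda$ and does not contain $i/2$, so it is closed and discrete. Therefore $t-\ell$ vanishes on $\mathcal F$ near $\mathcal Y\times\{\ell\}$. By the Nullstellensatz, near each point of $\mathcal F$ over $\ell$ a power of $t-\ell$ lies in the ideal generated by the components of $g_tp-p$. The estimate follows by compactness.
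\end{proof}

We next define the characteristic numbers. An \emph{admissible} connection on a holomorphic bundle over $\M$ is an ordinary smooth connection, not merely a $b$-connection, whose $(0,1)$ part in the interior is $\db$. An example is $\sum\rho_\nu\nabla^\nu$, where $\nabla^\nu$ makes the frame $e_\nu$ parallel; for $\bT^{1,0}\M$ one uses the coordinate frames. All characteristic forms will be those of admissible connections, and $\Td$ will stand for $\Td(\bT^{1,0}\M)$.

The number $\int_\M\Td\,\ch(E)$ does not depend on the connections, by Bott's vanishing argument \cite{BB}. Indeed, in a holomorphic frame the pullback to $\partial\M$ of an admissible connection form annihilates $\Vb$. So it lies in the differential ideal $\mathcal I$ generated by $dz^1,\dots,dz^n$, and so does its curvature. The pullback of the transgression form between two choices therefore lies in $\mathcal I^{n+1}=0$.

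Finally, let $\rr_\N$ be a smooth function equal to $\rr$ near $\N$, positive off $\N$, and equal to $1$ near the rest of the boundary. Choose a smooth complex $1$-form $\theta$ on $\M$, zero near $\partial\M\setminus\N$, whose $(0,1)$ part is $i\db\log\rr_\N$. Such forms exist locally (near $\N$ take $d(i\log\rr+z^0)$), hence globally. Put
\begin{equation*}
\omega=\frac{i}{2\pi}\,d\theta .
\end{equation*}
For $\lambda\in\C$ let $E_\lambda$ be $E$ with the holomorphic structure $\rr_\N^{-i\lambda}\db\,\rr_\N^{i\lambda}$. If $\nabla$ is admissible for $E$, then $\nabla+\lambda\theta$ is admissible for $E_\lambda$. The indicial family of $E_\lambda$ at $\N$ is $\D(\sigma+\lambda)$. Thus
\begin{equation}\label{Twist}
\ch(E_\lambda)=e^{\lambda\omega}\ch(E),\qquad H_{s+\Im\lambda}(t;E_\lambda)=e^{\lambda t}H_s(t;E).
\end{equation}

\section{Indicial cohomology}\label{sIndicial}

In this section we assume that $s=0$ is regular. Fix Hermitian metrics on $\bT^{1,0}\M$ and $E$, and write $\square$ for the $\db$-Laplacian on $\M$ or on $\X$. For real $\sigma$ its indicial family $\widehat\square(\sigma)=\{\D(\sigma),\D(\sigma)^\star\}$ is invertible and is elliptic with parameter. Let
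\begin{equation*}
K(\sigma)=\D(\sigma)^\star\,\widehat\square(\sigma)^{-1},\qquad\sigma\in\R .
\end{equation*}
Then $\{\D(\sigma),K(\sigma)\}=I$ and $K(\sigma)^2=0$. The derivative $\partial_\sigma^jK(\sigma)$ is a pseudodifferential operator with parameter of order $-1-j$, see \cite[\S9]{Sh}. In particular $\|K(\sigma)\|\leq C/(1+|\sigma|)$ on $L^2$. Also, for $N=2n+2$ the operator $\partial^N_\sigma K(\sigma)$ is of trace class, and its kernel is continuous and $O(|\sigma|^{-2})$.

\begin{proposition}\label{TraceProp}
There is $c>0$ such that $|\Im\sigma|\geq c(1+|\Re\sigma|)$ on $\Sigma$. One has $\sum_{|\sigma|\leq R}\dim\HH^q_\sigma=O(R^{2n+1})$, and for real $\sigma$,
\begin{equation}\label{TraceFormula}
\Str\big(\alpha\,\partial_\sigma^NK(\sigma)\big)=-\sum_{\sigma_0\in\Sigma}\mu(\sigma_0)\,\partial_\sigma^N\frac1{\sigma-\sigma_0}.
\end{equation}
\end{proposition}

We first reduce the stalks to finite dimensions. Let $B=\{\alpha,K(0)\}$, an operator of order $-1$ that preserves degrees. Then
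\begin{equation*}
\{\D(\sigma),K(0)\}=I+\sigma B .
\end{equation*}
Since $\D(\sigma)^2=0$ for all $\sigma$ and $K(0)^2=0$, the operator $B$ commutes with $\D(0)$, $\alpha$ and $K(0)$. For $\sigma_0\neq0$ let $F_{\sigma_0}=\bigoplus_qF^q_{\sigma_0}$ be the generalized eigenspace of $B$ for the eigenvalue $-1/\sigma_0$. It is a finite-dimensional space of smooth sections, invariant under these three operators.

\begin{lemma}\label{Multiplicity}
We have $\dim\HH^q_{\sigma_0}\leq\dim F^q_{\sigma_0}$ and $\mu(\sigma_0)=-\sum_q(-1)^qq\dim F^q_{\sigma_0}$.
\end{lemma}

\begin{proof}
Write $F=F_{\sigma_0}$. On the kernel of the Riesz projection onto $F$, the operator
\begin{equation*}
\tilde K(\sigma)=K(0)(I+\sigma B)^{-1}
\end{equation*}
is holomorphic near $\sigma_0$ and satisfies $\{\D(\sigma),\tilde K(\sigma)\}=I$. Hence $\HH^q_{\sigma_0}=H^q(F\otimes\mathcal P)$, where $\mathcal P$ is the space of scalar meromorphic germs at $\sigma_0$ modulo holomorphic ones.

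Let $J^q=F^q\cap\ker K(0)$. Since $\{\D(0),K(0)\}=I$, the operator $K(0)$ induces an isomorphism $F^q/J^q\to J^{q-1}$. Consider
\begin{equation*}
(J^q\oplus J^{q-1})\otimes\mathcal P\to F^q\otimes\mathcal P,\qquad (x,y)\mapsto x+\D(\sigma)y .
\end{equation*}
This is a chain map if the source is given the acyclic differential $(x,y)\mapsto(0,x)$. It is triangular, with diagonal entries the identity of $J^q$ and $K(0)\D(\sigma)=I+\sigma B$ on $J^{q-1}$. The determinant of the latter vanishes at $\sigma_0$ to order $\dim J^{q-1}$. So the map is surjective and its kernel has dimension $\dim J^{q-1}$. By the long exact sequence, $\HH^\bullet_{\sigma_0}$ is the cohomology of a complex whose term of degree $q$ has dimension $\dim J^q$. Both claims follow, since $\dim F^q=\dim J^q+\dim J^{q-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{TraceProp}]
We have $\{\D(\sigma),K(\Re\sigma)\}=I+i\Im\sigma\,\{\alpha,K(\Re\sigma)\}$. If $c$ is small and $|\Im\sigma|<c(1+|\Re\sigma|)$, this operator is invertible on $L^2$, hence on $C^\infty$ by ellipticity. It commutes with $\D(\sigma)$, which is therefore exact.

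The singular values of $B$ are $O(j^{-1/(2n+1)})$, and by Weyl's inequalities so are its eigenvalues. Together with Lemma~\ref{Multiplicity} this gives the bound on the dimensions.

Both sides of \eqref{TraceFormula} are now continuous in $\sigma$, so we may assume that $I+\sigma B$ is invertible. Omit the argument $\sigma$ and put $M=\tilde KK$. Then $K-\tilde K=\D M-M\D$, and since $\alpha$ anticommutes with $\D$,
\begin{equation*}
\alpha\,\partial_\sigma^N(\tilde K-K)=\partial_\sigma^N\{\D,\alpha M\}=\{\D,\alpha\,\partial_\sigma^NM\}+N\{\alpha,\alpha\,\partial_\sigma^{N-1}M\}.
\end{equation*}
The operator $\partial_\sigma^jM$ has order $-2-j$, so the right side has supertrace zero. We may thus replace $K$ by $\tilde K$ in \eqref{TraceFormula}.

Let $f=\partial_\sigma^N(I+\sigma B)^{-1}$, an operator of trace class commuting with $\alpha$, and let $\mathsf d$ be multiplication by $q$ in degree $q$. From $\mathsf d\alpha-\alpha\mathsf d=\alpha$ we get
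\begin{equation*}
\Str(\mathsf dBf)=\Str(\mathsf d\alpha K(0)f)-\Str(\alpha\mathsf dK(0)f)=\Str(\alpha\,\partial_\sigma^N\tilde K).
\end{equation*}
On $F_{\sigma_0}$ the only eigenvalue of $Bf$ is $\partial_\sigma^N(\sigma-\sigma_0)^{-1}$. Lidskii's theorem and Lemma~\ref{Multiplicity} now give \eqref{TraceFormula}.
\end{proof}

\section{The Hilbert series}\label{sHilbert}

\begin{theorem}\label{Meromorphic}
Let $s$ be regular. The series $H_s$ converges in a sector $\Im t>C|\Re t|$ and extends to a meromorphic function on $\C$ with poles in $\Lambda$. In the opposite sector,
\begin{equation}\label{Reciprocity}
H_s(t)=-\sum_{\Im\sigma>-s}\mu(\sigma)e^{-\sigma t}.
\end{equation}
Suppose that $\ell\in\Lambda\setminus0$ and that $\det(I-P_\gamma^k)\neq0$ whenever $k\ell_\gamma=\ell$. Then the pole at $\ell$ is at most simple, with residue
\begin{equation}\label{Residue}
\frac{i}{2\pi}\sum_{k\ell_\gamma=\ell}\frac{\ell_\gamma\,\tr h_\gamma^{-k}}{\det(I-P_\gamma^k)} .
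\end{equation}
\end{theorem}

Passing from $E$ to $E_\lambda$ multiplies $h_\gamma^{-1}$ by $e^{\lambda\ell_\gamma}$, so by \eqref{Twist} we may assume that $s=0$. The convergence of both series then follows from Proposition~\ref{TraceProp}.

The Fourier transform in $u$ shows that $\square$ is invertible on $L^2(\X)$. The operator $K=\db^\star\square^{-1}$ is a translation invariant pseudodifferential operator of order $-1$ on $\X$ with $\{\db,K\}=I$. It is convolution in $u$ with
\begin{equation*}
\check K(u)=\frac1{2\pi}\int e^{i\sigma u}K(\sigma)\,d\sigma .
\end{equation*}
Fix a smooth function $\phi(u)$ equal to $0$ for $u\leq0$ and to $1$ for $u\geq1$, and write $\db\phi$ also for exterior multiplication by this compactly supported form. If $t\notin\Lambda$, the kernel of $KU_t$ is smooth near the diagonal. We can therefore define (see the appendix)
\begin{equation}\label{Geometric}
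H(t)=\Str(\db\phi\,KU_t),\qquad t\in\C\setminus\Lambda .
\end{equation}

\begin{lemma}\label{HMero}
The function $H$ is meromorphic on $\C$. Under the hypothesis of Theorem~\ref{Meromorphic} on $\ell$, its pole at $\ell$ is at most simple, with residue \eqref{Residue}.
\end{lemma}

\begin{proof}
By \eqref{Cartan} and $\{\db,K\}=I$,
\begin{equation*}
\{\db,\ \db\phi\,K\inner_{\bar Z}U_t\}=\db\phi\,K\,\partial_{\bar t}U_t-\db\phi\,\inner_{\bar Z}U_t .
\end{equation*}
So \eqref{Commutator} gives
\begin{equation}\label{dbarH}
\partial_{\bar t}H=\Str(\db\phi\,\inner_{\bar Z}U_t).
\end{equation}
For $t\notin\Lambda$ the kernel of $U_t$ vanishes near the diagonal, so $H$ is holomorphic there. The kernel of $K$ is $O(\dist^{-2n-1})$ near the diagonal. By Lemma~\ref{Discrete}, $H$ grows at most like a power of $1/|t-\ell|$ at each $\ell\in\Lambda$. Thus $H$ is meromorphic.

The hypothesis on $\ell$ says that $(p,t)\mapsto(p,g_tp)$ is transversal to the diagonal for $t$ near $\ell$. Then \eqref{Geometric} defines a distribution in $t$ near $\ell$, and \eqref{dbarH} remains true. We compute its right side as in Guillemin's trace formula \cite{Gu}. The fixed set of $g_\ell$ is a finite union of orbits $\C/\ell_\gamma\Z$ of $Z$, one for each $\gamma$ with $k\ell_\gamma=\ell$. At a point of such an orbit, $dg_\ell=1\oplus P_\gamma^k$ for a suitable complement of $\C Z$. The operator in \eqref{dbarH} is composition with $g_t$ followed by a bundle map, and at that point the supertrace of the bundle map is
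\begin{equation*}
-(\bar Z\phi)\,\overline{\det(I-P^k_\gamma)}\,\tr h_\gamma^{-k}.
\end{equation*}
In coordinates $(z^0,z')$ with $Z=\partial_{z^0}$ and the orbit given by $z'=0$,
\begin{equation*}
\delta(g_tz-z)=|\det(I-P_\gamma^k)|^{-2}\,\delta(t-\ell)\,\delta(z').
\end{equation*}
On the orbit, $\phi=1$ for $\Im z^0\ll0$ and $\phi=0$ for $\Im z^0\gg0$. By Stokes' theorem the integral of $\bar Z\phi$ over $\C/\ell_\gamma\Z$ with respect to Lebesgue measure is $\ell_\gamma/2i$. Hence $\partial_{\bar t}H$ is $\pi\delta(t-\ell)$ times the number \eqref{Residue}. Since $\partial_{\bar t}(1/t)=\pi\delta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Meromorphic}]
It remains to identify $H$ on the imaginary axis. Let $y\neq0$ be real. Then $U_{iy}$ is the translation $f(u)\mapsto f(u-y)$. Since $\db\phi=\phi'(u)\beta$ and $\int\phi'=1$, we have $H(iy)=\int_\N\str(\beta\wedge\check K(-y))$. Integration by parts and \eqref{TraceFormula} give
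\begin{align*}
(iy)^NH(iy)&=\frac1{2\pi i}\int e^{-i\sigma y}\Str\big(\alpha\,\partial_\sigma^NK(\sigma)\big)\,d\sigma\\
&=-\frac1{2\pi i}\sum_{\sigma_0}\mu(\sigma_0)\int e^{-i\sigma y}\,\partial_\sigma^N\frac1{\sigma-\sigma_0}\,d\sigma .
\end{align*}
The interchange is justified by Proposition~\ref{TraceProp}, since the $L^1$ norm of the last integrand is $O(|\sigma_0|^{-2n-2})$. For $y>0$ the last integral equals $-2\pi i(iy)^Ne^{-i\sigma_0y}$ if $\Im\sigma_0<0$, and zero otherwise. For $y<0$ it equals $2\pi i(iy)^Ne^{-i\sigma_0y}$ if $\Im\sigma_0>0$, and zero otherwise. So $H$ agrees with the series $H_0$ on the positive imaginary axis and with the right side of \eqref{Reciprocity} on the negative one. The theorem now follows from Lemma~\ref{HMero}.
\end{proof}

\section{A parametrix}\label{sParametrix}

In this section $X$ is the interior of $\M$, the cylinder $\X$, or a compact complex manifold. In each case its complex dimension is $m=n+1$, and $E\to X$ is a holomorphic vector bundle. We write $T=T^{1,0}X$.

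\begin{definition}
A \emph{system of charts} consists of a Hermitian metric $h$ on $T$ and the following data, depending smoothly on $p\in X$:
\begin{enumerate}
\item a biholomorphism $\kappa_p$ from a neighborhood $O_p$ of $p$ onto the unit ball of $T_p$, with $\kappa_p(p)=0$ and differential equal to the identity at $p$;
\item a holomorphic trivialization $\tau_p:E|_{O_p}\to E_p$ equal to the identity at $p$.
\end{enumerate}
A system on $\X$ is \emph{adapted} if $|Z|$ is constant and, for small $t$,
\begin{equation*}
\kappa_p(g_tp')=\kappa_p(p')+tZ(p),\qquad \tau_p\circ g_t=\tau_p .
\end{equation*}
\end{definition}

A system of charts determines connections on $T$ and $E$: at $p$, differentiate in the trivializations $d\kappa_p$ and $\tau_p$.

To obtain a system on the interior of $\M$, set
\begin{equation}\label{Charts}
\begin{aligned}
\kappa_p(p')&=\sum_\nu\rho_\nu(p)\,(dz_\nu)_p^{-1}\big(z_\nu(p')-z_\nu(p)\big),\\
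\tau_p(p')&=\sum_\nu\rho_\nu(p)\,e_\nu(p)e_\nu(p')^{-1},
\end{aligned}
\end{equation}
and take a Hermitian metric on $\bT^{1,0}\M$ for whose limit $|Z|$ is constant. These maps are defined on balls of a fixed radius about $p$, with uniformly bounded derivatives. By the inverse function theorem they form a system of charts once the metric is multiplied by a large constant. The connections of this system are the admissible connections $\sum\rho_\nu\nabla^\nu$. Its translates converge to a system on $\X$, which is adapted because $Z=\partial_{z^0}$ in every limit chart and the limit frames are invariant. Formula \eqref{Charts} also gives systems of charts on compact complex manifolds. These are the only systems we shall use.

\begin{proposition}\label{Parametrix}
There are properly supported operators $Q$ and $S$ on $E$-valued $(0,\bullet)$-forms, of degrees $-1$ and $0$, with $Q$ pseudodifferential, $S$ smoothing, and
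\begin{equation*}
\{\db,Q\}=I-S .
\end{equation*}
They depend locally and continuously, in the $C^\infty$ topology, on the holomorphic structures and the system of charts. They have the following properties.
\begin{enumerate}
\item The form $\str S$ is the component of top degree of $\Td(T)\ch(E)$, computed with the connections of the system.
\item If $X=\X$, the system is adapted, and $\psi$ is a compactly supported $(0,1)$-form, then the mean of $\Str(\psi\wedge QU_t)$ over the circle $|t|=\e$ is zero for all small $\e>0$.
\end{enumerate}
\end{proposition}

We begin with the construction. Let $\mathcal U=\{(p,p'):p'\in O_p\}\subset X\times X$. Choose local holomorphic frames of $T$ and $E$. Let $v^0,\dots,v^n$ be the components of $\kappa_p(p')$, and put
\begin{equation*}
w_j=\sum_kh_{j\bar k}(p)\bar v^k,\qquad \eta_j=\db w_j ,
\end{equation*}
where $\db$ is the operator of $\mathcal U$. The $d\bar p^k$ and the $\eta_j$ form a frame of $\Lambda^{0,1}\mathcal U$. Under holomorphic changes of frame the $\eta_j$ transform like the $w_j$. Identify $\eta_j$ with the form $dw_j$ on $T_p$, and $E_{p'}$ with $E_p$ by means of $\tau_p$. Then a $(0,\bullet)$-form on $\mathcal U$ with values in $E_{p'}$ becomes, invariantly, a $(0,\bullet)$-form on $X$ with values in the $E_p$-valued $(0,\bullet)$-forms on the unit ball of $T_p$. By the chain rule in the variables $p,\bar p,v,w$,
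\begin{equation*}
\db=\db'+\db_v+A,\qquad \db'=\sum d\bar p^k\,\partial_{\bar p^k},\qquad \db_v=\sum\eta_j\,\partial_{w_j},
\end{equation*}
where
\begin{equation*}
A=\sum_j(\db_pv^j)\,\partial_{v^j}-(\db_p\tau)\tau^{-1}.
\end{equation*}
Here $\db_p$ is taken with $p'$ fixed, and all derivatives act on coefficients.

Let $\Gamma^j_{kl}=\Gamma^j_{lk}$ and $\Gamma^E_k$ be the coefficients of the two connections in holomorphic coordinates. With $\xi=p'-p$ we have $v^j=\xi^j+\frac12\sum\Gamma^j_{kl}\xi^k\xi^l+\cdots$ and $\tau=I+\sum\Gamma^E_k\xi^k+\cdots$. So $A$ is a $(0,1)$-form on $X$ with values in the space $\mathfrak g$ of operators
\begin{equation*}
\sum_j b^j(v)\partial_{v^j}+b(v),\qquad b^j=O(|v|^2),\quad b=O(|v|),
\end{equation*}
with $b^j$ scalar, $b$ a matrix, and all coefficients holomorphic on the ball. Under the rotations $v\mapsto e^{ix}v$, all terms in the Taylor series of an element of $\mathfrak g$ have weight at least one. The part of $A$ of weight one is
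\begin{equation}\label{WeightOne}
\tfrac12\sum\db\Gamma^j_{kl}\,v^kv^l\partial_{v^j}-\sum\db\Gamma^E_k\,v^k .
\end{equation}

On the fiber $T_p$ the operator $\sum\partial_{v^j}\partial_{w_j}$ is one quarter of the Euclidean Laplacian. Multiply its radial fundamental solution by a fixed radial cutoff, equal to $1$ near $0$ and supported in $|v|<1/(2m+2)$. Let $G_0$ be convolution with the result, and put
\begin{equation*}
Q_0=\sum_j\inner_{\partial_{w_j}}\partial_{v^j}G_0 ,
\end{equation*}
extended so as to anticommute with the $d\bar p^k$. Then $\{\db_v,Q_0\}=I-S_0$, where $S_0$ is convolution with a smooth radial function. Moreover $\{\db',Q_0\}=0$. To check this at a point, use a holomorphic frame in which $h$ is the identity to second order there; in that frame $Q_0$ is independent of $p$ to first order. Hence
\begin{equation*}
\{\db,Q_0\}=I-\mathcal R,\qquad \mathcal R=S_0-\{A,Q_0\},
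\end{equation*}
and $\mathcal R$ commutes with $\db$. Let $\pi:\mathcal U\to X$ be the second projection and $\Delta:X\to\mathcal U$ the diagonal map. Define
\begin{equation*}
Q=\Delta^*Q_0(I+\mathcal R+\dots+\mathcal R^m)\pi^*,\qquad S=\Delta^*\mathcal R^{m+1}\pi^* .
\end{equation*}
Then $\{\db,Q\}=I-S$, and both kernels are supported in $|v|\leq1/2$. The factors between $\Delta^*$ and $\pi^*$ are pseudodifferential in $v$ and smooth in $p$, so $Q$ is pseudodifferential. Since $\{A,Q_0\}$ has degree one in the $d\bar p^k$, its $(m+1)$-st power is zero. Every remaining term of $\mathcal R^{m+1}$ contains a factor $S_0$, so $S$ is smoothing. The local and continuous dependence on the data can be read off from the formulas.

\begin{proof}[Proof of Proposition~\ref{Parametrix}]
Fix $p$ and use a frame of $T$ that is orthonormal at $p$. By construction, the kernel forms \eqref{KernelForm} of $S$ and of $\psi\wedge Q$ over $p$ are
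\begin{equation*}
\sum_{l=0}^m\mathsf s_l(A,\dots,A)\qquad\text{and}\qquad\psi\wedge\sum_{l=0}^n\mathsf q_l(A,\dots,A).
\end{equation*}
Here $\mathsf s_l$ and $\mathsf q_l$ are continuous complex $l$-linear maps on $\mathfrak g$ that depend only on $m$ and the rank of $E$. The values of $\mathsf s_l$ are matrix-valued forms of type $(m,m-l)$ on the ball. Those of $\mathsf q_l$ are of type $(m,n-l)$ and are smooth away from $v=0$. In these forms $d\bar v^j$ is to be read as $\eta_j$, and $dv=dv^0\wedge\dots\wedge dv^n$ as a form in $p'$. Since $Q_0$ and $S_0$ are invariant, the maps are equivariant under $U(T_p)\times GL(E_p)$.

(1) The $w_j$ vanish on the diagonal, so $\Delta^*\eta_j=0$. Thus $\str S$ is, up to a fixed sign, the value at $v=0$ of $\tr\mathsf s_m(A,\dots,A)$. Under rotations $dv$ has weight $m$, and each of the $m$ arguments has weight at least one. So only \eqref{WeightOne} contributes. The resulting expression is complex multilinear in $m$ tensors of the form $\db\Gamma^j_{kl}$ or $\db\Gamma^E_k$, with values in $\Lambda^mT_p^*$. It is equivariant under $U(T_p)$, hence under $GL(T_p)$, and it is invariant under $GL(E_p)$.

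By the first fundamental theorem of invariant theory it is a combination of contractions in which $m$ lower $T$-indices are left free and are alternated. As $\Gamma^j_{kl}$ is symmetric in $k,l$, no factor carries two free indices, so each carries exactly one. The other indices are then contracted in cycles. Therefore $\str S$ is a universal polynomial in the traces of powers of the $(1,1)$ parts of the two curvatures. The curvatures have no $(0,2)$ part, so in top degree their $(2,0)$ parts do not contribute to such polynomials. Thus $\str S=\Psi(c(T),c(E))$ for a universal polynomial $\Psi$ of weighted degree $m$ in the Chern forms.

If $X$ is compact, $S$ is a smoothing chain map homotopic to the identity, so $\int_X\str S=\chi(X,E)$. By Hirzebruch's theorem, $\Psi$ and the part of degree $m$ of $\Td\cdot\ch$ have the same integral for every bundle of the given rank over a projective manifold of dimension $m$. The mixed Chern numbers of such pairs are linearly independent, see \cite{LP}. This proves (1).

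(2) Take $Z/|Z|$ as the element of index $0$ of the holomorphic frame of $T$. Applying $\db_p$ to the conditions that define an adapted system shows that the coefficients of $A$ do not depend on $v^0$. Write $v=(v^0,v')$. The Taylor series of $A$ then consists of terms of three kinds:
\begin{equation*}
v'^L\partial_{v^j}\ \ (j\geq1,\ |L|\geq2),\qquad v'^Lb\ \ (b\text{ constant},\ |L|\geq1),\qquad v'^L\partial_{v^0}\ \ (|L|\geq2).
\end{equation*}
Under rotations of $v'$ alone, the first two kinds have weight at least one and the third has weight at least two. Under rotations of $v^0$ alone, the first two kinds are invariant.

The form $\str(\psi\wedge QU_t)$ is obtained by pulling the kernel form of $\psi\wedge Q$ back by $p\mapsto(p,g_{-t}p)$. On this graph $v=(-t|Z|,0)$ and $w_j=-\bar t\,|Z|h_{j\bar0}$, so $\eta_j$ pulls back to $-\bar t\,|Z|\,\db h_{j\bar0}$. In particular $\eta_0$ pulls back to zero, since $h_{0\bar0}=1$. The form $dv$ and the trivialization $\tau_p$ are invariant under the flow and introduce no dependence on $t$. So for monomials $X_1,\dots,X_l$ of the above kinds, the only relevant components of $\tr\mathsf q_l(X_1,\dots,X_l)$ are
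\begin{equation*}
f(v)\,dv\wedge d\bar v^J,\qquad J\subset\{1,\dots,n\},\quad|J|=n-l .
\end{equation*}
Each contributes $f(-t|Z|,0)\,\bar t^{\,n-l}$ times a form independent of $t$.

Under rotations of $v'$ the form $dv\wedge d\bar v^J$ has weight $l$. By equivariance, $f(v^0,0)$ vanishes unless the weights of the $X_j$ add up to $l$. In that case no $X_j$ is of the third kind. Then $f\,dv\wedge d\bar v^J$ is invariant under rotations of $v^0$, that is, $f(e^{ix}v^0,0)=e^{-ix}f(v^0,0)$. So replacing $t$ by $e^{ix}t$ multiplies the contribution by $e^{-i(n-l+1)x}$. Since $l\leq n$, its mean over a circle is zero.
\end{proof}

\section{The Riemann--Roch theorem}\label{sRR}

Orient $\N$ by $\T$ followed by the complex orientation of a transversal. This is opposite to the boundary orientation.

\begin{theorem}\label{RiemannRoch}
Let $\M$ be a compact complex $b$-manifold and $E\to\M$ a holomorphic vector bundle. Let $\N=\partial\M$ and let $s$ be regular. Then the $\db$-complex on $\rr^sH_b^\infty(\M;{}^b\!\Lambda^{0,\bullet}\otimes E)$ has finite-dimensional cohomology, and as $t\to0$,
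\begin{equation}\label{Laurent}
H_s(t)=\chi_s(\M,E)-\sum_{k=0}^{n+1}t^{-k}\int_\M\omega^k\,\Td\,\ch(E)+O(t).
\end{equation}
In particular \eqref{RR} holds. For any union $\N$ of boundary components, the principal part at $0$ of the Hilbert series of $\N$ is
\begin{equation}\label{Principal}
\frac{i}{2\pi}\sum_{k=0}^{n}t^{-k-1}\int_\N\theta\wedge\omega^k\,\Td\,\ch(E).
\end{equation}
\end{theorem}

Suppose first that $\N=\partial\M$ and $s=0$. Since $\widehat\square(\sigma)$ is invertible for real $\sigma$, the operator $\square:H_b^{k+2}\to H_b^k$ is Fredholm for every $k$ \cite[Chapter 5]{Mel}. Let $\Pi$ be the orthogonal projection onto its kernel and $G$ its Green operator, which is bounded on $L^2_b$ and preserves $H_b^\infty$. With $K_\M=\db^\star G$ we have
\begin{equation*}
\{\db,K_\M\}=I-\Pi,\qquad \chi_0(\M,E)=\Str\Pi .
\end{equation*}
Harmonic forms belong to $H_b^\infty$, so their translates tend to zero with all derivatives. Let $Q_\M,S_\M$ be the operators of Proposition~\ref{Parametrix} for the system \eqref{Charts}. Their translates converge to the operators $Q,S$ of the adapted limit system on $\X$.

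\begin{lemma}\label{Limit}
The translates of the kernel of $K_\M S_\M$ converge locally uniformly to the kernel of $KS$.
\end{lemma}

\begin{proof}
Indicate translates by a subscript $R$, and let $R\to\infty$ along a sequence. Suppose that $f_R\to f$ in $C_c^\infty(\X)$. The sections $G_Rf_R$ are bounded in $L^2$ and satisfy $\square_RG_Rf_R=f_R-\Pi_Rf_R$. The last term tends to zero with all derivatives. By interior elliptic estimates, every subsequence has a further subsequence that converges in $C^\infty$ to an $L^2$ solution of $\square v=f$ on $\X$. This solution is unique. Hence $G_Rf_R\to\square^{-1}f$ and $(K_\M)_Rf_R\to Kf$ in $C^\infty$. Now take for $f_R$ the columns of the kernel of $(S_\M)_R$ at an arbitrary convergent sequence of points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{RiemannRoch}]
We continue with $\N=\partial\M$ and $s=0$. The function $\phi^R=\phi(\log\rr+R)$ has compact support in the interior of $\M$. Since $S_\M$ commutes with $\db$,
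\begin{equation*}
\{\db,\phi^RK_\M S_\M\}=\db\phi^R\,K_\M S_\M+\phi^R(I-\Pi)S_\M .
\end{equation*}
So \eqref{Commutator} gives
\begin{equation}\label{ThreeTerms}
\Str(\phi^R\Pi S_\M)=\Str(\phi^RS_\M)+\Str(\db\phi^R\,K_\M S_\M).
\end{equation}
If $f$ is harmonic, then
\begin{equation*}
(S_\M\phi^Rf,f)=(\phi^Rf,f)-(Q_\M(\db\phi^R\wedge f),f)\longrightarrow\|f\|^2
\end{equation*}
as $R\to\infty$. Summing with signs over an orthonormal basis, we see that the left side of \eqref{ThreeTerms} tends to $\chi_0(\M,E)$. Proposition~\ref{Parametrix}(1) and Lemma~\ref{Limit} give the limits of the other two terms, and we obtain
\begin{equation}\label{Index}
\chi_0(\M,E)=\int_\M\Td\,\ch(E)+\Str(\db\phi\,KS).
\end{equation}

On $\X$ we have
\begin{equation*}
K-Q-KS=K\{\db,Q\}-\{\db,K\}Q=KQ\db-\db KQ,
\end{equation*}
so $\db\phi\,(K-Q-KS)U_t=\{\db,\ \db\phi\,KQU_t\}$. The kernel of $KQ$ is smooth off the diagonal. For small $t\neq0$, \eqref{Geometric} and \eqref{Commutator} therefore give
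\begin{equation*}
H_0(t)=\Str(\db\phi\,QU_t)+\Str(\db\phi\,KSU_t).
\end{equation*}
Take the mean over $|t|=\e$. The left side gives $\CT H_0$. The first term on the right gives zero by Proposition~\ref{Parametrix}(2). The second term is continuous at $t=0$ because $KS$ is smoothing. Letting $\e\to0$ we find that $\CT H_0=\Str(\db\phi\,KS)$. With \eqref{Index} this proves \eqref{RR} for $s=0$.

Now let $s$ be any regular number and let $\Im\lambda=-s$. Multiplication by $\rr_\N^{i\lambda}$ is an isomorphism from the complex of $E_\lambda$ with weight $0$ onto that of $E$ with weight $s$. By \eqref{Twist} and the case just proved,
\begin{equation*}
\chi_s(\M,E)=\int_\M e^{\lambda\omega}\,\Td\,\ch(E)+\CT\big(e^{\lambda t}H_s(t)\big).
\end{equation*}
The right side is a polynomial in $\lambda$, and the identity holds on a line. Comparing coefficients gives \eqref{Laurent}.

Finally let $\N$ be arbitrary. A change of $s$ alters $H_s$ by an entire function, so we may take $s$ regular for the whole boundary. For real $\lambda$ we have $\chi_s(\M,E_\lambda)=\chi_s(\M,E)$, and the Hilbert series of $\partial\M\setminus\N$ does not depend on $\lambda$. By \eqref{RR} for $E_\lambda$, the right side of the last display, now formed with the data of $\N$, is again independent of $\lambda$. So for $k\geq 0$ the coefficient of $t^{-k-1}$ in $H_s$ is $-\int_\M\omega^{k+1}\Td\,\ch(E)$. Stokes' theorem gives \eqref{Principal}.
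\end{proof}

The constant term is not given by a characteristic form on the boundary, as the following example illustrates.

\begin{example}
Let $f$ be an automorphism of a compact complex manifold $Y$. Let $\N$ be the quotient of $Y\times\R$ by $(p,y+1)\sim(f(p),y)$, with $\T=\partial_y$, $\Vb=T^{0,1}Y\oplus\C\T$, $i\beta=dy$, and $E$ trivial. Such boundaries arise from flat bundles with fiber $Y$ over punctured Riemann surfaces. Solving the equation in $y$ identifies the indicial complex, up to quasi-isomorphism, with the mapping cone of $f^*-e^{-\sigma}$ on $H^\bullet(Y,\mathcal O)$. Hence $\dim\HH^q_\sigma$ is the algebraic multiplicity of $e^{-\sigma}$ as an eigenvalue of $f^*$ on $H^q(Y,\mathcal O)$. Let $L$ be the logarithm of $f^*$ whose eigenvalues have imaginary parts in $(s,s+2\pi)$. Then
\begin{equation*}
H_s(t)=\frac{\Str e^{tL}}{1-e^{2\pi it}},\qquad \CT H_s=\frac12\chi(Y,\mathcal O)+\frac i{2\pi}\Str L .
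\end{equation*}
Here \eqref{Principal} is Hirzebruch's formula for $Y$, and \eqref{Residue} is the fixed point formula of Atiyah and Bott \cite{AB} for the powers of $f$.
\end{example}

\section{Zeta functions}\label{sZeta}

Fix a regular $s$, and $\e>0$ smaller than all periods of $\T$. By Theorem~\ref{Meromorphic}, if $\Im\sigma$ is near $-s$, then $e^{\sigma t}H_s(t)$ decays exponentially as $|\Im t|\to\infty$, uniformly in vertical strips. For such $\sigma$ define
\begin{equation*}
\zeta_\pm(\sigma)=\exp\Big(-\int_{\pm\e-i\infty}^{\pm\e+i\infty}e^{\sigma t}H_s(t)\,\frac{dt}t\Big).
\end{equation*}
We call $\T$ \emph{nondegenerate} if $\det(I-P_\gamma^k)\neq0$ for all closed orbits $\gamma$ and all $k\neq0$.

\begin{theorem}\label{Zeta}
The functions $\zeta_\pm$ extend meromorphically to $\C$ and have order $\mu(\sigma_0)$ at each point $\sigma_0$. They satisfy
\begin{equation}\label{Functional}
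\zeta_+(\sigma)=\exp\big(-2\pi i\CT(e^{\sigma t}H_s(t))\big)\,\zeta_-(\sigma).
\end{equation}
If $\N=\partial\M$, the exponential factor equals $\exp\big(2\pi i\int_\M e^{\sigma\omega}\Td\,\ch(E)\big)$.

If $\T$ is nondegenerate, then as $\Re\sigma\to\mp\infty$ along $\Im\sigma=-s$ there is an asymptotic expansion to all exponential orders,
\begin{equation}\label{Euler}
\log\zeta_\pm(\sigma)\sim-\sum_\gamma\sum_{\pm k\geq1}\frac{e^{k\sigma\ell_\gamma}\,\tr h_\gamma^{-k}}{|k|\det(I-P_\gamma^k)} .
\end{equation}
If in addition $a=0$ and the series converges absolutely at some point, then \eqref{Euler} is an equality in a half-plane.
\end{theorem}

Convergence has to be assumed in the last statement, because the denominators may be very small.

\begin{proof}
The residue theorem gives \eqref{Functional}. The second form of the factor follows from \eqref{Laurent}, since $\chi_s$ is an integer. For the remaining claims we treat $\zeta_+$; the other sign is handled in the same way.

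Let $t_\pm=\e\pm iy$, with $y$ so large that these points lie in the sectors of Theorem~\ref{Meromorphic}. Integrating the two series term by term gives
\begin{multline}\label{LogDer}
\frac{\zeta_+'}{\zeta_+}(\sigma)=\sum_{\Im\sigma_0<-s}\mu(\sigma_0)\frac{e^{(\sigma-\sigma_0)t_+}}{\sigma-\sigma_0}
+\sum_{\Im\sigma_0>-s}\mu(\sigma_0)\frac{e^{(\sigma-\sigma_0)t_-}}{\sigma-\sigma_0}\\
-\int_{t_-}^{t_+}e^{\sigma t}H_s(t)\,dt .
\end{multline}
The right side is meromorphic on $\C$, with simple poles and integer residues $\mu(\sigma_0)$. This proves the first claim. Moving the line of integration to $\Re t=R$ and using \eqref{Residue} gives \eqref{Euler}, and likewise its derivative, with remainder $O(e^{R\Re\sigma})$.

Suppose now that $a=0$. Then $\{\D(\sigma),\inner_\T\}=\mathcal L_\T+\sigma$, where $\mathcal L_\T=\{\Db,\inner_\T\}$. The group $e^{t\mathcal L_\T}$ commutes with $\D(\sigma)$ and has norm at most $e^{C|t|}$ on $L^2$. For $\sigma\in\Sigma$ choose a nonzero $\D(\sigma)$-harmonic form $f$. The derivative of $e^{t(\mathcal L_\T+\sigma)}f$ is exact, so $(e^{t(\mathcal L_\T+\sigma)}f,f)=\|f\|^2$ for all real $t$. It follows that
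\begin{equation}\label{Strip}
\Sigma\subset\{|\Re\sigma|\leq C\}.
\end{equation}
Thus the series of Theorem~\ref{Meromorphic} converge in the open upper and lower half-planes, and \eqref{LogDer} holds for every $y>0$. Taking $y=1/|\sigma|$ and using Proposition~\ref{TraceProp}, we find that $\zeta_+'/\zeta_+=O(|\sigma|^{2n+1})$ in a left half-plane.

If the series in \eqref{Euler} converges absolutely at some point, its derivative is bounded in a left half-plane. The difference between that derivative and $\zeta_+'/\zeta_+$ then has polynomial growth there, and it decays faster than every exponential along a horizontal ray. By the Phragm\'en--Lindel\"of principle it is zero. Both sides of \eqref{Euler} tend to zero along the ray, so they are equal.
\end{proof}

For the Ruelle zeta function the denominators cancel, and convergence can be proved. Let $\N$ be any compact CR manifold of hypersurface type and dimension $2n+1$, with CR structure $\overline{\mathcal K}$. Let $\T$ be a real vector field transversal to $\mathcal K\oplus\overline{\mathcal K}$ whose flow preserves $\overline{\mathcal K}$. Then $\overline{\mathcal K}$ and $\T-i\partial_u$ span a complex structure on $\N\times\R$. With defining functions $e^{\pm u}$ at its two ends, $\N\times[-\infty,\infty]$ is a compact complex $b$-manifold. At the end $u=-\infty$ we have $a=0$, and we may take for $\theta|_\N$ the real form that vanishes on $\overline{\mathcal K}$ and equals $1$ on $\T$. Let $W=\bT^{1,0}/\C Z$, a holomorphic bundle of rank $n$.

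\begin{corollary}\label{Ruelle}
Suppose that the transversal CR vector field $\T$ is nondegenerate. Then the number of its closed orbits of period at most $T$ grows at most exponentially in $T$. The product $\zeta_{\mathrm R}(\lambda)=\prod_\gamma(1-e^{-\lambda\ell_\gamma})$ extends meromorphically to $\C$, and
\begin{equation*}
\zeta_{\mathrm R}(\lambda)=\pm\exp\Big(-\lambda\int_\N\theta\wedge c_n(W)\Big)\,\zeta_{\mathrm R}(-\lambda).
\end{equation*}
\end{corollary}

\begin{proof}
Take for $E$ the virtual bundle $\sum_j(-1)^j\Lambda^jW^*$. Our theorems and their proofs are additive in $E$, so they apply to it. Here $\tr h_\gamma^{-k}=\det(I-P_\gamma^k)$. By \eqref{Strip} and Theorem~\ref{Meromorphic}, the jump $H_s(t+i0)-H_s(t-i0)$ across the real axis can be computed either from the two series or from the poles. This gives
\begin{equation*}
\sum_\sigma\mu(\sigma)e^{-\sigma t}=\sum_\gamma\sum_{k\neq0}\ell_\gamma\,\delta(t-k\ell_\gamma)
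\end{equation*}
as distributions on $\R\setminus0$. Apply both sides to the translate by $T$ of a fixed nonnegative test function. By \eqref{Strip} and Proposition~\ref{TraceProp} the left side is $O(e^{CT})$. The terms on the right are nonnegative and the $\ell_\gamma$ are bounded below. The exponential bound follows.

The series \eqref{Euler} therefore converge absolutely in half-planes, and Theorem~\ref{Zeta} gives $\zeta_\pm(\sigma)=\zeta_{\mathrm R}(\mp\sigma)$. Use a connection on $\bT^{1,0}$ for which $Z$ is parallel along $\N$, such as $\sum\rho_\nu\nabla^\nu$, and the induced connections on the $\Lambda^jW^*$ there. Then $\Td\,\ch(E)=c_n(W)$ on $\N$, so \eqref{Principal} reduces to $\frac{i}{2\pi t}\int_\N\theta\wedge c_n(W)$. Now \eqref{Functional} gives the functional equation up to a constant factor. Letting $\lambda\to0$ shows that the constant is $\pm1$.
\end{proof}

\begin{example}
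Let $\N$ be the unit tangent bundle of a compact oriented hyperbolic $3$-manifold, and let $\T$ be the geodesic vector field. If $z$ and $w$ are the endpoints of a geodesic on the sphere at infinity, then $(z,\bar w)$ are transversal holomorphic coordinates for the flow. The differential of the contact form $\theta$ is a multiple of $\Re\big(dz\wedge dw/(z-w)^2\big)$, which has type $(1,1)$ in these coordinates. So $\ker\theta$ carries a $\T$-invariant CR structure, the twistor structure of \cite{Le}. The flow is Anosov and preserves no metric. Corollary~\ref{Ruelle} recovers, without the Selberg trace formula, the known continuation and functional equation of its Ruelle zeta function.

If $\eta$ is a closed real $1$-form pulled back from the $3$-manifold, we may replace $\beta$ by $\beta+\eta|_{\Vb}$. The complex periods become $\ell_\gamma+i\int_\gamma\eta$. When $\eta$ is not exact they do not lie on a line through the origin, so no defining function makes $a$ constant. Theorems~\ref{Meromorphic}, \ref{RiemannRoch} and~\ref{Zeta} apply to these boundaries as well.
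\end{example}

\appendix

\section{Supertraces}

For an operator of trace class on a graded space, $\Str$ is the alternating sum of the traces in the various degrees.

Let $X$ be a complex manifold of dimension $m$ and $B$ an operator on $E$-valued $(0,\bullet)$-forms whose Schwartz kernel is smooth near the diagonal. The pointwise supertrace of the kernel on the diagonal is a density $\str B$, which we regard as a form of top degree. We write $\Str B=\int_X\str B$ when this form has compact support. If $B$ is odd and its kernel also has compact support in the left variable, then
\begin{equation}\label{Commutator}
\Str\{\db,B\}=0 .
\end{equation}
Indeed, the left side depends only on the kernel near the diagonal. We may therefore assume that the kernel is smooth and compactly supported, and integrate by parts.

Suppose instead that $B_t$ depends on a parameter $t\in\C$ and that its kernel, as a distribution on $X\times X\times\C$, is conormal to a submanifold transversal to $\{p=p'\}$. Then $\Str B_t$ is defined as a distribution in $t$. Formula \eqref{Commutator} persists, by approximation with smooth kernels and the continuity of restriction \cite[Theorems 8.2.3 and 8.2.4]{Ho}.

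An operator $B$ of degree zero can be written as
\begin{equation}\label{KernelForm}
Bf(p)=\int_{p'}f(p')\wedge\mathsf k(p,p').
\end{equation}
Here the \emph{kernel form} $\mathsf k$ is a current of type $(0,m)$ on $X\times X$ with values in $\Hom(E_{p'},E_p)\otimes\Lambda^{m,0}_{p'}$, and the differentials in $p'$ are moved to the right before integrating. Checking on monomials gives $\str B=\pm\tr\Delta^*\mathsf k$, with a sign that depends only on $m$. If $g$ is an automorphism of $(X,E)$, a change of variables shows that $\str(Bg^*)$ is obtained in the same way from the pullback of $\mathsf k$ by $p\mapsto(p,g^{-1}p)$.

\end{document}
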